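\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\N}{\mathcal N}
\newcommand{\X}{\mathcal X}
\newcommand{\brk}[1]{\langle #1\rangle}

\begin{document}
\title{Well-posedness beyond the logarithm for singular surface quasi-geostrophic equations: saddle points are the only obstruction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the inviscid equation
\[
\partial_t\theta+\nabla^\perp\Gamma\theta\cdot\nabla\theta=0
\]
with an unbounded Fourier multiplier $\Gamma$. Chae, Jeong, Na and Oh proved local existence when $\Gamma$ grows logarithmically, and stronger singularities are known to cause ill-posedness. We prove local well-posedness of smooth solutions for singularities of \emph{arbitrary} order and data of arbitrary size, provided that the data have no saddle points or degenerate critical points. This covers periodic stratifications, fronts, and finite-energy vortices in the plane. For $\Gamma$ of order $\beta\in(0,2)$ the condition is also necessary: the problem is solvable for all data near a given datum if and only if that datum satisfies it, even within classes of real-analytic functions. We also extend the long-time existence theorem for the $\delta$-SQG equations to the singular side $\delta<0$ for such data.
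\end{abstract}

\section{Introduction}

\subsection{Main results}

The subject of this paper is the generalized surface quasi-geostrophic (SQG) equation
\begin{equation}\label{eq}
\partial_t\theta+u\cdot\nabla\theta=0,\qquad u=\Gamma\nabla^\perp\theta,
\end{equation}
where $\nabla^\perp=(-\partial_2,\partial_1)$ and $\Gamma$ is a Fourier multiplier with symbol $\gamma$. We call $\gamma$ \emph{admissible} if it is smooth and radial and
\begin{equation}\label{adm}
1\le\gamma(\xi)\le C_0\brk{\xi}^{C_0},\qquad |\partial^\nu\gamma(\xi)|\le C_\nu\brk{\xi}^{-|\nu|}\gamma(\xi)\quad(|\nu|\ge1),
\end{equation}
where $\brk\xi=(1+|\xi|^2)^{1/2}$. Examples are $\brk\xi^\beta$ and $\log^\mu(10+|\xi|^2)$ for any $\beta,\mu>0$. Adding a constant to $\gamma$ does not change \eqref{eq}, and on $\T^2$ only the lattice values of $\gamma$ matter. So on $\T^2$ we also cover $\Lambda^\beta=(-\Delta)^{\beta/2}$ and the multiplier $\log(10+\Lambda)$ of the Ohkitani model.

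We write
\[
\theta=F(w),\qquad w=\bar w+q,\qquad q(t,\cdot)\in H^\infty(\Omega):=\textstyle\bigcap_sH^s(\Omega),
\]
in one of three settings:
\begin{enumerate}
\item[(i)] $\Omega=\T^2$, $F(w)=w$, and $\bar w=0$ or $\bar w=x_2$ (periodic data, without or with a mean gradient);
\item[(ii)] $\Omega=\T\times\R$ and $\bar w=x_2$ (fronts);
\item[(iii)] $\Omega=\R^2$ and $\bar w=\brk x$ (vortices).
\end{enumerate}
In (ii) and (iii), $F$ is any smooth function on $\R$ such that $F'$ is bounded and never zero, and $F''/F'$ is bounded with all its derivatives. Exponential and algebraic tails are allowed. For instance, $F(w)=(1+e^w)^{-1}$ in (iii) gives $\theta\in H^\infty(\R^2)$. In each setting $F(\bar w)$ is a steady state, and $q$ may be arbitrarily large.

We say that $q_0$ is \emph{saddle-free} if
\[
\det\nabla^2w_0>0\quad\text{at every critical point of }w_0=\bar w+q_0 .
\]
This is an open condition. By counting indices, it means that $\theta_0$ has no critical point in (i) and (ii), and a single nondegenerate extremum in (iii). Our first result is that such data are well-posed, however singular the velocity is.

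\begin{maintheorem}\label{A}
Let $\gamma$ be admissible and let $q_0\in H^\infty$ be saddle-free. Then there are $T>0$ and a unique solution of \eqref{eq} with $q\in C^\infty([-T,T];H^\infty)$ and $q(0)=q_0$.

For some finite $m$, the same $T$ serves for all $H^\infty$ data in an $H^m$-neighborhood of $q_0$. There the solution depends continuously on the data, and each Sobolev norm of the solution is bounded in terms of one Sobolev norm of the data. The time, the neighborhood and the bounds depend on $\gamma$ only through the constants in \eqref{adm}.
\end{maintheorem}

\begin{remark}
Up to the sign of time, Theorem \ref{A} includes $\Gamma=\Delta$, the asymptotic model of large-scale quasi-geostrophic flow \cite{LM}. It also includes $\Gamma=\Lambda$ on $\T^2$, the scalar model of electron magnetohydrodynamics discussed in \cite{CJO}. No nontrapping condition is imposed, and on $\T^2$ none could hold.
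\end{remark}

Our second result is the converse. Let $\X$ be any Fr\'echet space that is continuously and densely embedded in $H^\infty$. One may take $H^\infty$ itself, or the Gevrey and analytic classes $\{q:e^{\tau\brk D^a}q\in L^2\}$ with $a,\tau>0$.

\begin{maintheorem}\label{B}
Let $\gamma$ be admissible, with $\gamma(\xi)/|\xi|^\beta\to1$ as $|\xi|\to\infty$ for some $0<\beta<2$. There is $s_*=s_*(\beta)$ with the following property. The set of $q_0\in\X$ which are not saddle-free, and for which \eqref{eq} has a solution $q\in L^\infty([0,T];H^{s_*})$ for some $T>0$, is meagre in $\X$.
\end{maintheorem}

The data that are not saddle-free form the closure of an open subset of $\X$ (Step 1 of the proof of Theorem \ref{B}). The two theorems therefore give a criterion.

\begin{corollary}\label{cor}
Let $\gamma$ be as in Theorem \ref{B} and let $q_0\in\X$. All data in some $\X$-neighborhood of $q_0$ admit a local smooth solution if and only if $q_0$ is saddle-free.
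\end{corollary}

\begin{remark}
No periodic function is saddle-free. So for $\Gamma=\Lambda^\beta$ with $0<\beta<2$, generic real-analytic data on $\T^2$ have no $C^\infty$ solution on any time interval. The authors of \cite{CJNO} expected that analyticity would fail to propagate; in fact smoothness itself is lost at once. Genericity cannot be dropped, since $\cos x_1\cos x_2$ is a steady state.
\end{remark}

Finally, the uniformity in Theorem \ref{A} lets us approach the Ohkitani model from both sides.

\begin{maintheorem}\label{C}
Let $q_0\in H^\infty$ be saddle-free. There is $T>0$ such that, for $0<|\delta|\le1$, equation \eqref{eq} with $\Gamma=\brk D^{-\delta}$ has a smooth solution $\theta^\delta$ on $|t|\le T/|\delta|$. Let $\theta$ solve \eqref{eq} with $\Gamma=-\log\brk D$ and the same data. Then for all $s$ and $\epsilon>0$,
\[
\sup_{|t|\le T/|\delta|}\|\theta^\delta(t)-\theta(\delta t)\|_{H^s}\le C_{s,\epsilon}|\delta|^{1-\epsilon}.
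\]
\end{maintheorem}

\subsection{Previous works}

\noindent\textbf{Well-posedness up to the logarithm.} Chae, Constantin, C\'ordoba, Gancedo and Wu \cite{CCCGW} proved local well-posedness for $\Gamma=\Lambda^\beta$ with $-1<\beta<0$. They also treated powers of the logarithm in the presence of fractional dissipation. In part of the well-posed range, forced blow-up was obtained recently in \cite{CDLM}.

For Ohkitani's model \cite{Oh}, Chae, Jeong, Na and Oh \cite{CJNO} removed the dissipation by letting the Sobolev exponent decrease in time. They also proved existence up to time $\delta^{-1}$, and convergence to the Ohkitani model, for the $\delta$-SQG equations with $\delta>0$. Their results hold for all data in $H^s$ with $s$ large, but they stop at logarithmic growth. To our knowledge, Theorem \ref{A} is the first well-posedness theorem for \eqref{eq} beyond that growth.

\medskip
\noindent\textbf{Ill-posedness for singular multipliers.} Chae, Jeong and Oh \cite{CJO} proved norm inflation in Sobolev spaces for a wide class of unbounded $\gamma$, and nonexistence in a fixed $H^s(\T\times\R)$. Their method builds on \cite{JO1} and uses wave packets near shear flows with a whole line of critical points. The energy $\|\Gamma^{1/2}\cdot\|_{L^2}$ for the linearized equation, which we use throughout, comes from \cite{CJO}. A line of critical points is not stable under perturbation. Theorem \ref{B} concerns nondegenerate saddles, which are stable, and it allows an arbitrary loss of regularity between data and solution.

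\medskip
\noindent\textbf{Quasilinear dispersive equations.} The closest positive result is due to Jeong and Oh \cite{JO2}. They solved electron magnetohydrodynamics on $\R^3$ for nonvanishing, asymptotically uniform, nontrapping fields. As in \cite{MMT}, the derivative loss is recovered there by local smoothing, which we do not use.

\medskip
\noindent\textbf{Related techniques.} Commuting with fields tangent to level sets goes back to Chemin \cite{Ch}, and energies built on material derivatives are common in free boundary problems \cite{CL}. Our iteration follows Saint Raymond's version \cite{SR} of the Nash--Moser theorem. Baire's theorem has served to prove nonexistence since Lewy \cite{Le}. Lemma \ref{hardy} is in the spirit of the above-threshold radial point estimates of Melrose and Vasy \cite{Me,Va}. Theorem \ref{B} is reminiscent of Syrovatskii's prediction of current sheets at magnetic X-points \cite{Sy}.

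\subsection{Ideas of the proof}

Put $D=\partial_t+u\cdot\nabla$ and $V=\nabla^\perp\theta\cdot\nabla$. The linearization of \eqref{eq} is
\begin{equation}\label{lin}
D\phi=V\Gamma\phi .
\end{equation}
Since $V$ is skew-adjoint, $\brk{\Gamma\phi,\phi}$ is under control. Differentiating in $x$ produces the term $(\partial V)\Gamma\phi$, which loses the full order of $\Gamma$.

We differentiate instead with operators that map first integrals of $V$ to first integrals. These commute with $V$ up to multiples of $V$, and $V\Gamma\phi$ is a time derivative. The estimates therefore close if we count a time derivative as \emph{one} derivative, whatever the order of $\Gamma$. Enough such operators exist exactly when there is no saddle. This gives tame estimates in space-time Sobolev spaces, and Theorem \ref{A} follows by iteration.

At a saddle the model is $\partial_t\phi=(z_2\partial_2-z_1\partial_1)\Lambda^\beta\phi$. For $\phi=\phi(z_2)$ this is essentially the one-dimensional model in \cite{CJNO}, and frequencies reach infinity in finite time. However, a packet of frequency $\lambda$ localized near the saddle spreads along the separatrix by the time its frequency is $\lambda^2$. It then returns along a homoclinic loop. Only a thin tail reaches higher frequencies, and the returning waves might cancel it.

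We therefore argue by contradiction. If all nearby data had regular solutions, so would \eqref{lin}. For regular solutions, a Hardy inequality lets us propagate the operator $\partial_1\partial_2$, which commutes with the model. This controls all returning waves. Regular solutions also have no flux through infinite frequency. Together these facts bound a fixed linear functional of the data $\Phi$ by a norm of $\partial_1\partial_2\Phi$. That bound fails for nearly one-dimensional data.

\subsection{Open problems}

We do not prove Theorem \ref{B} for $\beta\ge2$, or for $\log^\mu$ with $\mu>1$. We have not optimized $s_*$ or the loss of derivatives in Theorem \ref{A}. It would be interesting to know whether saddle-free solutions can blow up when $\beta>0$, and whether data with saddles admit a unique solution that is singular only on the separatrices.

\section{Proofs}

Theorems \ref{A} and \ref{C} are proved in \S\ref{sA}, and Theorem \ref{B} in \S\ref{sB}. We write $\|\cdot\|_s$ for the norm of $H^s(\Omega)$ and $\|v\|_\pm=\|\Gamma^{\pm1/2}v\|_{L^2}$. The symbolic calculus with weight $\gamma$ \cite[\S18.5]{Ho} gives an integer $m_0$ such that
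\begin{equation}\label{comm}
\|cv\|_\pm\lesssim\|c\|_{C^{m_0}}\|v\|_\pm,\qquad \|[c\,\partial_i,\Gamma]v\|_-\lesssim\|c\|_{C^{m_0}}\|v\|_+\quad(i=1,2).
\end{equation}
Here $m_0$ and the constants depend only on the constants in \eqref{adm}.

\subsection{Local well-posedness for saddle-free data}\label{sA}

All our energy estimates are instances of the following lemma.

\begin{lemma}\label{energy}
Let $u$ be divergence-free and bounded in $C^{m_0}$, let $D=\partial_t+u\cdot\nabla$, and let $J(t)$ be a skew-adjoint first-order differential operator. If $v$ and $r$ are sufficiently regular and $Dv=J(\Gamma v+r)+g$, then for $0\le t\le1$,
\[
\|v(t)\|_+\lesssim\|v(0)\|_++\sup_{[0,t]}\|r\|_-+\int_0^t\big(\|Dr\|_-+\|g\|_+\big)\,dt' .
\]
The constant does not depend on $J$.
\end{lemma}

\begin{proof}
The function $\tilde v=v+\Gamma^{-1}r$ solves $D\tilde v=J\Gamma\tilde v+\tilde g$, where
\[
\tilde g=g+\Gamma^{-1}Dr-\Gamma^{-1}[D,\Gamma]\Gamma^{-1}r .
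\]
Since $\operatorname{Re}\brk{J\Gamma\tilde v,\Gamma\tilde v}=0$, we have
$\frac d{dt}\|\tilde v\|_+^2=\brk{[D,\Gamma]\tilde v,\tilde v}+2\operatorname{Re}\brk{\tilde g,\Gamma\tilde v}$.
Now apply \eqref{comm} and Gr\"onwall's inequality.
\end{proof}

Two sufficiently regular solutions $\theta,\tilde\theta$ of \eqref{eq} satisfy $D(\tilde\theta-\theta)=\tilde V\Gamma(\tilde\theta-\theta)$. Hence
\begin{equation}\label{stab}
\|\tilde\theta(t)-\theta(t)\|_+\lesssim\|\tilde\theta(0)-\theta(0)\|_+ ,
\end{equation}
which gives uniqueness.

Next we describe the commuting fields. Let $w(t,x)$ be smooth, not necessarily a solution, and let $V=\nabla^\perp F(w)\cdot\nabla$. Let $Y$ be a space-time vector field such that $Yt$ is constant and $Yw$ depends only on $t$. Taking the Lie derivative along $Y$ of the identity $\iota_V(dx_1\wedge dx_2)=-d_xF(w)$ gives $[Y,V]=aV$, where $a=(Yw)(F''/F')(w)-\operatorname{div}_xY$. Thus
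\begin{equation}\label{YV}
Y'V=VY,\qquad Y':=Y-a .
\end{equation}
Away from critical points this applies to
\[
Y_1=\nabla^\perp w\cdot\nabla,\qquad Y_2=|\nabla w|^{-2}\nabla w\cdot\nabla ,
\]
since $Y_1w=0$ and $Y_2w=1$.

Equation \eqref{eq} reads $P(q)=0$, where
\[
P(q)=\partial_tq+u\cdot\nabla w,\qquad u=\Gamma\nabla^\perp F(w).
\]
Let $|\cdot|_n$ be the norm of $H^n([0,1]\times\Omega)$. Since $F(\bar w)$ is steady, $P$ maps $H^\infty([0,1]\times\Omega)$ to itself. We call an element of this space \emph{flat} if it vanishes to infinite order at $t=0$.

\begin{lemma}\label{tame}
Let $q_0$ be saddle-free. There are $\epsilon_0>0$ and an integer $d$ with the following property. Let $q\in H^\infty([0,1]\times\Omega)$ satisfy $\sup_t\|q(t)-q_0\|_5\le\epsilon_0$. For each flat $f$ there is a flat $h$ with $P'(q)h=f$ and
\[
|h|_n\le C_n\big(|f|_{n+d}+|q|_{n+d}|f|_d\big)\qquad(n\ge0).
\]
The constants $C_n$ depend on $q$ only through an upper bound for $|q|_d$.
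\end{lemma}

\begin{proof}
For $\phi=F'(w)h$, the equation $P'(q)h=f$ becomes
\begin{equation}\label{linf}
D\phi=V\Gamma\phi+b\phi+F'(w)f,\qquad b=(F''/F')(w)\,P(q).
\end{equation}

\emph{Step 1: the commuting operators.} Suppose first that $w_0$ has a critical point, so that we are in setting (iii). For small $\epsilon_0$, each $w(t,\cdot)$ has exactly one critical point $x_*(t)$, a nondegenerate minimum with value $c(t)$. Put $H=w-c(t)$ and
\[
z=\Big(\int_0^1(1-s)\nabla^2w\big(t,x_*+s(x-x_*)\big)\,ds\Big)^{1/2}(x-x_*).
\]
For a fixed small $\eta>0$, this is a coordinate system on $\{H<4\eta\}$ in which $H=|z|^2$. There $V=\varrho\mathcal R$, where $\mathcal R=z_1\partial_{z_2}-z_2\partial_{z_1}$ and $\varrho$ is real and nonvanishing.

Take cutoffs $0\le\zeta_0(H),\zeta_1(H)\le1$. The first is $1$ for $H\le2\eta$ and $0$ for $H\ge3\eta$. The second is $0$ for $H\le\eta$ and $1$ for $H\ge2\eta$. Both commute with $V$. Let
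\[
Y_0=\zeta_0\,\partial_t|_{z}+(1-\zeta_0)\big(\partial_t-(\partial_tH)Y_2\big),
\]
where $\partial_t|_z$ is the time derivative at fixed $z$. Then $Y_0t=1$ and $Y_0w=\dot c$, so \eqref{YV} holds for $Y_0$.

View $z$ as a complex variable, so that $\partial_z\mathcal R=(\mathcal R+i)\partial_z$ and $\partial_{\bar z}\mathcal R=(\mathcal R-i)\partial_{\bar z}$. For $j+k+l=n$ and $k+l\ge1$, consider the triples
\[
\begin{array}{lll}
\N=Y_0^n,&\N'=Y_0'^n,&J=V;\\[2pt]
\N=\zeta_1Y_1^kY_2^lY_0^j,&\N'=\zeta_1Y_1'^kY_2'^lY_0'^j,&J=V;\\[2pt]
\N=\zeta_0\partial_z^k\partial_{\bar z}^lY_0^j,\quad&\N'=\zeta_0\varrho\,\partial_z^k\partial_{\bar z}^l\varrho^{-1}Y_0'^j,\quad&J=V+i(k-l)\varrho .
\end{array}
\]
In the last $J$ we cut $\varrho$ off outside the support of $\zeta_0$. If $w_0$ has no critical point, we take $\zeta_0=0$, $\zeta_1=1$ and $H=w$. In all cases:
\begin{enumerate}
\item[(a)] $\N'V=J\N$, and $J$ is skew-adjoint.
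\item[(b)] $\N$ and $\N'$ have the same principal part, in which the coefficient of $\partial_t^n$ is constant.
\item[(c)] Modulo lower-order terms, each space-time derivative of order $n$ is a combination of the operators $\N'$ with smooth bounded coefficients.
\end{enumerate}

Put $M_j=1+|q|_{j+d_0}$. By the Moser inequalities, we can fix $d_0$ so that $u$, $b$ and the coefficients of all the first-order operators above have space-time $C^{j+m_0+1}$ norms $\lesssim M_j$. We will take $d>d_0$. Then $M_1\lesssim1$, and interpolation gives $M_{i+1}M_{j+1}\lesssim M_{i+j+1}$. By the Leibniz rule, the coefficient of a derivative of order $n-j$ in $\N$, in $\N'$, or in the remainder in (c) has $C^{m_0+1}$ norm $\lesssim M_j$.

\emph{Step 2: the a priori estimate.} Let $\phi$ be a flat solution of \eqref{linf}. Put $e_n(t)=\sum_{|\nu|\le n}\|\partial_{t,x}^\nu\phi(t)\|_+$. By (a), $v=\N'\phi$ satisfies $Dv=J(\Gamma v+r)+g$ with
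\[
r=(\N\Gamma-\Gamma\N')\phi,\qquad g=[D,\N']\phi+\N'\big(b\phi+F'(w)f\big).
\]
By (b), the top-order part of $r$ is a sum of terms $[c\,\partial_i,\Gamma]\partial_{t,x}^\nu\phi$ with $|\nu|=n-1$ and $\partial_i$ spatial. The other terms have the form $c\,\Gamma\partial^\nu_{t,x}\phi$ or $\Gamma(c\,\partial^\nu_{t,x}\phi)$ with $|\nu|\le n-1$. Put
\[
\Sigma_n=\sum_{j=1}^nM_{j+1}\sup_te_{n-j}+\sum_{j=0}^nM_{j+1}|f|_{n-j+d_0}.
\]
For $d_0$ large enough, \eqref{comm} gives
\[
\|r\|_-\lesssim\Sigma_n,\qquad \|Dr\|_-+\|g\|_+\lesssim e_n+\Sigma_n .
\]
Lemma \ref{energy} and (c) yield $e_n(t)\lesssim\Sigma_n+\int_0^te_n$, so $\sup e_n\lesssim\Sigma_n$. Induction on $n$ and interpolation now give
\begin{equation}\label{tamephi}
|\phi|_n\lesssim\sum_{j=0}^nM_{j+1}|f|_{n-j+d_0}\lesssim|f|_{n+d}+|q|_{n+d}|f|_d .
\end{equation}

\emph{Step 3: existence.} In the term $V\Gamma\phi$ of \eqref{linf}, replace $\gamma$ by $\gamma_N=(\gamma^{-1}+N^{-1})^{-1}$. This symbol has order zero. The new equation is a scalar first-order equation with real principal symbol, so it has a flat $H^\infty$ solution. The symbols $2\gamma_N$ satisfy \eqref{adm} uniformly in $N\ge1$. Hence \eqref{tamephi} holds uniformly, and a weak limit solves \eqref{linf}.

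Finally, define $h$ by the transport equation $Dh=f+Y_1\Gamma\phi$ with $h(0)=0$. It obeys the claimed bound after an increase of $d$. Both $F'(w)h$ and $\phi$ solve $Dv=bv+V\Gamma\phi+F'(w)f$ with zero data. Thus they coincide, and $P'(q)h=f$.
\end{proof}

We include the iteration, since we need its uniformity.

\begin{lemma}[cf.\ \cite{SR}]\label{NM}
Let $A$ be a $C^2$ map from flat functions with $|v|_{3d}\le\epsilon_1\le1$ to flat functions. Suppose that
\[
|A(v)|_n\le C_n(1+|v|_{n+d}),\qquad |A'(v)h|_{2d}\le C_0|h|_{3d},\qquad |A''(v)(h,h)|_{2d}\le C_0|h|_{3d}^2 .
\]
Suppose also that $A'(v)h=f$ always has a flat solution with $|h|_n\le C_n(|f|_{n+d}+|v|_{n+d}|f|_{2d})$. If $|A(0)|_{2d}$ is small in terms of $\epsilon_1$ and finitely many $C_n$, then $A(v)=0$ has a flat solution. Each $|v|_n$ is bounded in terms of $\epsilon_1$ and finitely many of the constants.
\end{lemma}

\begin{proof}
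Extend flat functions by zero to $t<0$. Let $S_N$ be convolution at scale $1/N$ with a Schwartz kernel that is supported in $t\ge0$, has integral one, and has vanishing higher moments (see \cite{Ry}). Then $S_N$ preserves flatness, $|S_Nv|_{n+k}\lesssim N^k|v|_n$, and $|v-S_Nv|_n\lesssim N^{-k}|v|_{n+k}$.

Let $N_{j+1}=N_j^{5/4}$ with $N_0$ large, and let $v_0=0$. Solve $A'(v_j)h_j=-A(v_j)$ and put $v_{j+1}=v_j+S_{N_j}h_j$. As long as $|v_j|_{3d}\le\epsilon_1$,
\[
|h_j|_n\lesssim_n1+|v_j|_{n+2d},\qquad 1+|v_{j+1}|_{n+2d}\lesssim_nN_j^{2d}(1+|v_j|_{n+2d}).
\]
Since $11<9\cdot\frac54$, it follows that $|h_j|_n\lesssim_nN_j^{9d}$. For $n=20d$ the constant is independent of $N_0$.

Put $a_j=|A(v_j)|_{2d}$. Then $|h_j|_d\lesssim a_j$, and Taylor's formula gives
\[
a_{j+1}\lesssim|S_{N_j}h_j|_{3d}^2+|h_j-S_{N_j}h_j|_{3d}\lesssim N_j^{4d}a_j^2+N_j^{-8d}.
\]
If $a_0\le N_0^{-6d}$, induction gives $a_j\le N_j^{-6d}$ and $|v_j|_{3d}\lesssim N_0^{-4d}$, so the iteration continues. Interpolating between the two bounds for $h_j$ shows that $\sum_j|h_j|_n<\infty$ for every $n$.
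\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Replacing $F$ by $-F$ reverses time, so we consider $t\ge0$. The equation determines the formal Taylor coefficients $q_j=\partial_t^jq(0)\in H^\infty$. Let $\chi\in C_c^\infty(-2,2)$ equal $1$ on $[-1,1]$, and put
\[
W=q_0+\sum_{j\ge1}\chi(t/\tau_j)\frac{t^j}{j!}q_j,\qquad \tau_j=\frac{\epsilon\,2^{-j}}{1+\|q_j\|_{j+5}} .
\]
For small $\epsilon$ we have $\|W(t)-q_0\|_5\le\epsilon_0/3$. Each $|W|_n$ is bounded in terms of one Sobolev norm of $q_0$, and $P(W)$ is flat.

Define
\[
A(v)=P(W+v)-P(W)+\chi(t/T)P(W).
\]
By flatness, $|\chi(t/T)P(W)|_n\lesssim T|P(W)|_{n+1}$. The Moser inequalities and Lemma \ref{tame} show that $A$ satisfies the hypotheses of Lemma \ref{NM}, with $d$ large, $\epsilon_1$ small, and constants independent of $T$. Also $|A(0)|_{2d}\lesssim T$. For small $T$ we obtain a zero $v$ of $A$, and $q=W+v$ solves \eqref{eq} on $[0,T]$.

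Only finitely many norms of the data enter the choice of $T$, and $\gamma$ enters only through \eqref{adm}. This proves the uniformity statements.

Uniqueness is \eqref{stab}. If the data converge in $H^\infty$, then \eqref{stab} and interpolation with the uniform bounds show that the velocities converge. The transport equation then gives convergence of $q$ in every norm.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Let $\gamma_\delta=1+(1-\brk\xi^{-\delta})/\delta$ and $\gamma_0=1+\log\brk\xi$. These symbols satisfy \eqref{adm} uniformly for $|\delta|\le1$. Theorem \ref{A} gives solutions $\Theta_\delta$ of \eqref{eq} with multiplier $\Gamma_\delta$ on a common interval $[-T,T]$, with uniform bounds. Since $\brk\xi^{-\delta}=1+\delta-\delta\gamma_\delta$, we have $\theta^\delta(t)=\Theta_\delta(-\delta t)$, and likewise $\theta(t)=\Theta_0(-t)$.

Let $D$ be the material derivative of $\Theta_0$. Then
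\[
D(\Theta_\delta-\Theta_0)=\nabla^\perp\Theta_\delta\cdot\nabla\Gamma_\delta(\Theta_\delta-\Theta_0)-\big((\Gamma_\delta-\Gamma_0)\nabla^\perp\Theta_0\big)\cdot\nabla\Theta_\delta .
\]
The last term is $O(\delta)$ in every $H^s$. Indeed, $\gamma_\delta-\gamma_0=O(\delta)$ as a symbol of order two, and the term vanishes if both functions are replaced by $F(\bar w)$. Lemma \ref{energy} gives $\|\Theta_\delta-\Theta_0\|_{L^2}\lesssim|\delta|$, and interpolation finishes the proof.
\end{proof}

\subsection{Nonexistence in the presence of a saddle}\label{sB}

From now on $\gamma$ is as in Theorem \ref{B} and $\sigma=\beta/2\in(0,1)$, so that $\|\cdot\|_\pm\simeq\|\cdot\|_{\pm\sigma}$. Fix $\rho$ and $\kappa$ with
\[
1-\sigma<\rho<\frac1{1+\sigma},\qquad \kappa=\rho+\sigma>1 .
\]
The next lemma is the key estimate. It gains more than one derivative over $\partial_x\partial_y\psi$. Its a priori regularity assumption is essential: the function $\log|xy|$ is annihilated by both operators on the right.

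\begin{lemma}\label{hardy}
Let $V_0=y\partial_y-x\partial_x$ and $Q_r=(-r,r)^2$. For $\psi\in H^2(Q_4)$,
\[
\|\psi\|_{H^\rho(Q_{1/2})}\lesssim M:=\|\partial_x\partial_y\psi\|_{H^{-\sigma}(Q_4)}+\|V_0\psi\|_{H^1(Q_4)}+\|\psi\|_{H^{1-\sigma}(Q_4)} .
\]
\end{lemma}

\begin{proof}
With $\chi$ as above, put $v=\chi(x/2)\chi(y)\psi$. Then $\|\partial_x\partial_yv\|_{H^{-\sigma}}\lesssim M$. For $|x|\le2$ we have $V_0v=f$, where
\[
f=\chi(x/2)\chi(y)V_0\psi+e,\qquad e=\chi(x/2)\,y\chi'(y)\psi .
\]
The identity $y\partial_y^2\psi=\partial_yV_0\psi-\partial_y\psi+x\partial_x\partial_y\psi$ shows that $\partial_ye$, $\partial_x\partial_ye$ and $\partial_y^2e$ are all $O(M)$ in $H^{-\sigma}$. Hence $\partial_ye$ is $O(M)$ in $H^{1-\sigma}\subset L^2$, and $\|\partial_yf\|_{L^2}\lesssim M$.

Let a tilde denote the Fourier transform in $y$, and put $p(x,\eta)=\eta\tilde v(x,\eta)$. Then
\begin{equation}\label{euler}
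(x\partial_x+\eta\partial_\eta)p=-\eta\tilde f\quad(|x|\le2),\qquad i\partial_xp=\widetilde{\partial_x\partial_yv}.
\end{equation}
Let $S=\{|x|\le1,\ 1\le|\eta|\le2\}$ and $n(r,K)=\|p(rx,K\eta)\|_{L^2(S)}$. For $K\ge1$ put
\[
r=K^{-\sigma/(1+\sigma)},\qquad L=rK,\qquad \nu=\frac1{1+\sigma}-\frac12>0 .
\]
Then $L^\sigma=1/r$, $rL\ge1$ and $K^{-1/2}/r=K^{-\nu}$.

Integrating the first equation in \eqref{euler} along rays gives
\begin{equation}\label{ray}
|n(1,K)-n(r,L)|+|n(1,2K)-n(r/2,L)|\lesssim M\int_{r/2}^1(\mu^2K)^{-1/2}\frac{d\mu}\mu\lesssim MK^{-\nu}.
\end{equation}

Let $\bar p(\eta)$ be the mean of $p$ over $|x|\le r/2$. On $L\le|\eta|\le2L$, split $p$ into its $x$-frequencies below and above $L$. We apply the Poincar\'e inequality to the first part and bound the second part directly in $L^2$. By the second equation in \eqref{euler},
\[
\|p-\bar p\|_{L^2(|x|\le r,\ L\le|\eta|\le2L)}\lesssim(rL^\sigma+L^{\sigma-1})M\lesssim rL^\sigma M .
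\]
By Jensen's inequality, $\|\bar p(L\eta)\|_{L^2(S)}\le n(r/2,L)$. Therefore
\[
n(r,L)\le n(r/2,L)+C(rL)^{-1/2}rL^\sigma M=n(r/2,L)+CMK^{-\nu}.
\]

Together with \eqref{ray}, this gives $n(1,K)\le n(1,2K)+CMK^{-\nu}$. Since $p\in L^2$, we know that $n(1,K)\to0$ as $K\to\infty$. Summing downward from infinity yields $n(1,K)\lesssim MK^{-\nu}$, that is,
\[
\|\tilde v\|_{L^2(|x|\le1,\ K\le|\eta|\le2K)}\lesssim MK^{-1/(1+\sigma)} .
\]
This controls $\rho$ derivatives in $y$. Exchanging $x$ and $y$ completes the proof.
\end{proof}

We call $w_0$ \emph{generic} if its critical points are nondegenerate and have distinct critical values (modulo $2\pi$ when $\Omega=\T^2$ and $\bar w=x_2$). There are then finitely many critical points, and the components of the level sets are compact.

\begin{lemma}\label{global}
Let $w_0$ be generic and $V=\nabla^\perp F(w_0)\cdot\nabla$. There are finitely many pairs of second-order operators $\N_i,\N_i'$, whose coefficients are bounded with all derivatives, such that $\N_i-\N_i'$ has order one, $\N_i'V=V\N_i$, and
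\begin{equation}\label{H}
\|\psi\|_\rho\lesssim\sum_i\|\N_i\psi\|_{-\sigma}+\|V\psi\|_1+\|\psi\|_{1-\sigma}\qquad(\psi\in H^2).
\end{equation}
Near each saddle, one of the $\N_i$ equals $\partial_{z_1}\partial_{z_2}$ in Morse coordinates, and the others vanish.
\end{lemma}

\begin{proof}
Consider a critical point with value $c$, and let $\mathcal C$ be the component of its level set that contains it. Put $H=w_0-c$ near $\mathcal C$. Let $\zeta=\zeta(H)$ be a cutoff that equals $1$ near $\mathcal C$ and is supported in a thin invariant neighborhood of $\mathcal C$.

\emph{Extrema.} In Morse coordinates $H=\pm|z|^2$ and $V=\varrho\mathcal R$. Take $\N=\zeta\Delta_z$ and $\N'=\varrho\N\varrho^{-1}$. Since $\N$ is elliptic near the point, the right side of \eqref{H} controls $\psi$ in $H^{2-\sigma}\subset H^\rho$ there.

\emph{Saddles.} In Morse coordinates $H=z_1z_2$ and $V=\varrho V_0$, where $V_0=z_2\partial_{z_2}-z_1\partial_{z_1}$ and $\varrho\neq0$. Let $\chi_0$ be supported in the chart and equal to $1$ near the saddle. Put
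\[
\N=\zeta\big(\chi_0\,\partial_{z_1}\partial_{z_2}+(1-\chi_0)\,Y_2HY_2\big).
\]
For any function $k$, we have $\N k(H)=\zeta\,(Hk')'$, which is again a function of $H$.

Away from the saddle, use local coordinates $(H,s)$ with $V=\partial_s$. The operator $[V,\N]$ has order at most two and annihilates all functions of $H$, so each of its terms contains $\partial_s$. Hence $[V,\N]=\mathcal BV$ for a unique first-order operator $\mathcal B$. Near the saddle $V_0$ commutes with $\N$, so $\mathcal B=\varrho\N\varrho^{-1}-\N$ is smooth there as well. We take $\N'=\N+\mathcal B$.

After a dilation, Lemma \ref{hardy} controls $\psi$ in $H^\rho$ near the saddle. The rest of $\mathcal C$ consists of homoclinic orbits, so each of its points flows into that neighborhood in finite time. The formula
\[
\psi=\psi\circ e^{sV}-\int_0^s(V\psi)\circ e^{s'V}\,ds'
\]
and compactness extend the control to a neighborhood of $\mathcal C$.

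\emph{The remaining region.} Let $\zeta$ be a smooth first integral of $V$ which vanishes near all critical components, and which equals $1$ on a neighborhood of the closed set not yet controlled. Take $\N=\zeta(Y_1^2+Y_2^2)$ and $\N'=\zeta(Y_1'^2+Y_2'^2)$. Then $\N'V=V\N$ by \eqref{YV}, and $\N$ is uniformly elliptic where $\zeta=1$. This proves \eqref{H}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Fix an integer $k$ with $\kappa(1-1/k)>1$. The argument uses finitely many derivatives of the background solution and of solutions to \eqref{lin}. Their number depends only on $\beta$, and we choose $s_*\ge20$ large enough to provide them.

\medskip
\emph{Step 1: reduction to the linearized equation.} Let $\mathcal K\subset\X$ be the closed set of data that are not saddle-free. Since $\X$ is dense in $H^\infty$, it realizes all $2$-jets at finitely many given points. It also contains a finite-dimensional subspace whose gradients span $\R^2$ at each point of a given compact set.

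Thus an arbitrarily small perturbation in $\X$ turns a critical point with $\det\nabla^2w_0\le0$ into a nondegenerate saddle. In particular, $\mathcal K$ is the closure of its interior. By Sard's theorem, further small perturbations make $w_0$ generic.

Let $\mathcal S_n\subset\X$ be the set of data that have a solution on $[0,1/n]$ with $\sup_t\|q\|_{s_*}\le n$. It is closed, by \eqref{stab} and interpolation. We must show that $\mathcal S_n\cap\mathcal K$ has empty interior. Suppose it does not. Then there is an interior point $q_0$ for which $w_0$ is generic and has a saddle. Let $\theta$ be its solution.

For $q_1\in\X$ and small $\epsilon$, let $\theta^\epsilon$ be the solution with data $q_0+\epsilon q_1$, and put $\phi^\epsilon=(\theta^\epsilon-\theta)/\epsilon$. Then $\|\phi^\epsilon\|_\sigma\lesssim1$ by \eqref{stab}, and $\|\phi^\epsilon\|_{s_*}\lesssim\epsilon^{-1}$. Hence $\|\phi^\epsilon\|_5\lesssim\epsilon^{-1/4}$, and
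\[
D\phi^\epsilon-V\Gamma\phi^\epsilon=\epsilon\,\nabla^\perp\phi^\epsilon\cdot\nabla\Gamma\phi^\epsilon=O_{H^\sigma}(\epsilon^{1/2}).
\]
Lemma \ref{energy} gives $\|\phi^\epsilon-\phi^{\epsilon/2}\|_\sigma\lesssim\epsilon^{1/2}$. By interpolation, $\|\phi^\epsilon-\phi^{\epsilon/2}\|_{s_*/4}\lesssim\epsilon^{1/8}$. Summing over dyadic $\epsilon$, we conclude:
\begin{equation}\label{reg}
\text{for every }q_1\in\X,\ \eqref{lin}\text{ has a solution in }L^\infty([0,1/n];H^{s_*/4})\text{ with data }F'(w_0)q_1 .
\end{equation}
We will not use any bound on these solutions in that space.

Compose with the area-preserving flow $X(t)$ of $u$. Equation \eqref{lin} becomes
\begin{equation}\label{lag}
\partial_t\phi=V\psi,\qquad \psi=G(t)\phi:=\big(\Gamma(\phi\circ X^{-1})\big)\circ X ,
\end{equation}
where $V=\nabla^\perp\theta_0\cdot\nabla$ no longer depends on time. The operator $G$ is an invertible pseudodifferential operator of order $\beta$, with principal symbol $\gamma((\nabla X)^{-T}\xi)$. Its time derivatives, and its iterated commutators with vector fields, also have order $\beta$. Lemma \ref{energy} holds with $(\partial_t,G)$ in place of $(D,\Gamma)$.

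\medskip
\emph{Step 2: concentrated data.} Take Morse coordinates $z$ at a saddle, so that $V=\varrho V_0$. After exchanging $z_1$ and $z_2$ if necessary, $\varrho>0$. Let $\Phi\in C_c^\infty(\R^2)$ be real, and put
\[
a=\|\partial_1\partial_2\Phi\|_{\dot H^\sigma}.
\]
Below, $C$ denotes constants independent of $\Phi$ and $\lambda$. The symbols $\lesssim$, $O$ and $o$ may depend on $\Phi$, and they refer to $\lambda\to\infty$.

By density, we can choose data in \eqref{reg} with
\[
\phi(0)=\lambda^{1-\sigma}\Phi(\lambda z)+O_{H^N}(\lambda^{-N})
\]
for a large fixed $N$. We work on $I=[0,\lambda^{-\beta}]$.

Since $V$ vanishes at the saddle, $\|V^l\phi(0)\|_{\sigma+j\beta}\lesssim\lambda^{j\beta}$ for $l,j\le k$. Use \eqref{lag} and commute each $V$ to the right. This expresses $\partial_t^j\phi(0)$ as a sum of operators of order $j\beta$ applied to $V^l\phi(0)$ with $l\le j$. Hence $\|\partial_t^j\phi(0)\|_\sigma\lesssim\lambda^{j\beta}$.

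Apply Lemma \ref{energy} with $v=\partial_t^j\phi$, $J=V$ and $r=[\partial_t^j,G]\phi$. Induction on $j$ and Gr\"onwall's inequality give
\begin{equation}\label{time}
\sup_I\|\partial_t^j\phi\|_\sigma\lesssim\lambda^{j\beta}\qquad(0\le j\le k).
\end{equation}

\medskip
\emph{Step 3: propagation of $\partial_1\partial_2$.} Define $B\ge1$ by $B^\kappa=1+\sup_I\|\phi\|_{\sigma+\kappa}$. It is finite by \eqref{reg}. For the Littlewood--Paley piece $P_K\phi$, we have $\|P_K\phi\|_\sigma\lesssim\min(1,(B/K)^\kappa)$. The Landau--Kolmogorov inequality on $I$ and \eqref{time} then give
\[
\lambda^{-\beta}\|\partial_tP_K\phi\|_\sigma\lesssim\min\big(1,(B/K)^{\kappa(1-1/k)}\big).
\]
By the choice of $k$, we can sum over dyadic $K$ to get
\begin{equation}\label{interp}
\sup_I\big(\|\phi\|_{\sigma+b}+\lambda^{-\beta}\|\partial_t\phi\|_{\sigma+b}\big)\lesssim B^b\qquad(0<b\le1).
\end{equation}

By Lemma \ref{global}, $v=\N_i'\phi$ satisfies $\partial_tv=V(Gv+r)$ with $r=(\N_iG-G\N_i')\phi$. The operator in parentheses and its time derivative have order $\beta+1$. So \eqref{interp} with $b=1$ gives
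\[
\sup_I\|r\|_{-\sigma}+\int_I\|\partial_tr\|_{-\sigma}\lesssim B .
\]
Also $\|v(0)\|_\sigma\le Ca\lambda^2+o(\lambda^2)$. Lemma \ref{energy} now yields
\begin{equation}\label{Nest}
\sup_I\big(\|\N_i\phi\|_\sigma+\|\N_i\psi\|_{-\sigma}\big)\le Ca\lambda^2+o(\lambda^2)+O(B).
\end{equation}

We insert this in \eqref{H}. We have $\|\psi\|_\rho\simeq\|\phi\|_{\sigma+\kappa}$. Moreover $\|V\psi\|_1=\|\partial_t\phi\|_1\lesssim\lambda^{2\sigma}B^{1-\sigma}$, by \eqref{interp} with $b=1-\sigma$. Young's inequality gives
\[
B^\kappa\lesssim\lambda^2+B+\lambda^{2\sigma}B^{1-\sigma}\lesssim\lambda^2+B .
\]
Since $\kappa>1$, it follows that
\begin{equation}\label{Bsmall}
\sup_I\big(\|\phi\|_{1+\sigma}+\|\psi\|_{1-\sigma}\big)\lesssim B\lesssim\lambda^{2/\kappa}=o(\lambda^2).
\end{equation}

\medskip
\emph{Step 4: rescaling.} Let $\chi_1$ equal $1$ near the saddle and be supported where one of the $\N_i$ equals $\partial_1\partial_2$. For $\tau\in[0,1]$ and $z\in\R^2$ put
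\[
\phi_\lambda(\tau,z)=\lambda^{\sigma-1}(\chi_1\phi/\varrho)(\lambda^{-\beta}\tau,z/\lambda),\qquad
\psi_\lambda(\tau,z)=\lambda^{-\sigma-1}(\chi_1\psi)(\lambda^{-\beta}\tau,z/\lambda).
\]
Then
\[
\partial_\tau\phi_\lambda=V_0\psi_\lambda+E_\lambda ,
\]
where $E_\lambda$ is supported in $|z|\gtrsim\lambda$ and its $L^2$ norm is bounded by a power of $\lambda$. By \eqref{time}, \eqref{Nest} and \eqref{Bsmall}, uniformly in $\tau$,
\begin{equation}\label{scaled}
\|\phi_\lambda\|_{\dot H^\sigma}+\|\partial_1\partial_2\phi_\lambda\|_{\dot H^\sigma}+\|\psi_\lambda\|_{H^{-\sigma}}\lesssim1,\qquad
\|\partial_1\partial_2\psi_\lambda\|_{H^{-\sigma}}\le Ca+o(1).
\end{equation}

Let $g(\xi)=\varrho(0)|L\xi|^\beta$, where $L=(\partial z/\partial x)^T$ at the saddle. Let $\Upsilon$ satisfy $\hat\Upsilon\in C_c^\infty(\R^2\setminus\{0\})$. On $I$ we have $\nabla X\to\mathrm{Id}$, so we can freeze the symbol of $G$ at the saddle. The transpose of $G$ maps $\chi_1\Upsilon(\lambda z)$ to $\lambda^\beta\chi_1(|LD|^\beta\Upsilon)(\lambda z)$, up to an error $o(\lambda^{\sigma-1})$ in $H^{-\sigma}$. Pairing with $\phi$, which is bounded in $H^\sigma$, shows that
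\[
R_\lambda:=\hat\phi_\lambda-g^{-1}\hat\psi_\lambda\longrightarrow0\quad\text{in }\mathcal D'(\R^2\setminus\{0\})\text{ for each }\tau .
\]
Fix $c>0$. By \eqref{scaled}, $|\xi|^\sigma\brk{\xi_1\xi_2}R_\lambda$ is bounded in $L^2(|\xi|>c)$. Also $|\xi|^{-\sigma}\brk{\xi_1\xi_2}^{-1}\in L^2(|\xi|>c)$. Hence, for every bounded function $b(\tau,\xi)$ supported in $|\xi|\ge c$,
\begin{equation}\label{weak}
\int_0^1\!\!\int b\,R_\lambda\,d\xi\,d\tau\longrightarrow0 .
\end{equation}

\medskip
\emph{Step 5: the flux identity.} Let $\mathcal Z=\xi_2\partial_{\xi_2}-\xi_1\partial_{\xi_1}$, so that $\widehat{V_0\psi_\lambda}=-\mathcal Z\hat\psi_\lambda$. The time needed to reach infinity along $g\mathcal Z$ is
\[
\ell(\xi)=\int_0^\infty\frac{ds}{g(e^{-s}\xi_1,e^s\xi_2)}\qquad(\xi_2\ne0).
\]
This function is smooth, positive and homogeneous of degree $-\beta$, and $\mathcal Z\ell=-1/g$.

Let $\omega(\xi)$ be smooth and homogeneous of degree zero, equal to $1$ for $|\xi_1|\le|\xi_2|$ and to $0$ for $|\xi_1|\ge2|\xi_2|$. Let $\alpha$ be smooth, equal to $1$ on $(-\infty,\frac12]$ and to $0$ on $[1,\infty)$. Put
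\[
\mu(\tau,\xi)=\omega(\xi)\,\alpha\big(\tau+\ell(\xi)\big).
\]
This is a symbol of order zero supported in $|\xi|\ge c$ for some $c>0$. It satisfies $\mu(1,\cdot)=0$ and $\mathcal Z\mu=-g^{-1}\partial_\tau\mu+\alpha\,\mathcal Z\omega$.

By \eqref{reg}, $\psi_\lambda$ is a compactly supported $H^3$ function. So we may integrate by parts in $\xi$ with no contribution from infinity:
\[
\frac d{d\tau}\int\mu\,\hat\phi_\lambda\,d\xi=\int(\partial_\tau\mu)R_\lambda\,d\xi+\int\alpha\,(\mathcal Z\omega)\,\hat\psi_\lambda\,d\xi+\int\mu\,\hat E_\lambda\,d\xi .
\]
Integrate over $\tau\in[0,1]$. The first term on the right tends to zero by \eqref{weak}. The third tends to zero because the kernel of $\mu(\tau,D)$ decays rapidly for $|z|\ge1$. The second integrand is supported where $|\xi_1|\simeq|\xi_2|\gtrsim c$. By \eqref{scaled} and $\sigma<1$, that term is at most
\[
C\big\||\xi|^{\sigma-2}\big\|_{L^2(|\xi|\ge c)}\|\partial_1\partial_2\psi_\lambda\|_{H^{-\sigma}}\le Ca+o(1).
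\]
Since $\hat\phi_\lambda(0)\to\hat\Phi/\varrho(0)$ in $L^1$, we arrive at
\begin{equation}\label{false}
\Big|\int\mu(0,\xi)\hat\Phi(\xi)\,d\xi\Big|\le C\|\partial_1\partial_2\Phi\|_{\dot H^\sigma},
\end{equation}
with $C$ independent of $\Phi$. By density, \eqref{false} holds for all real Schwartz functions $\Phi$.

Now take $\hat\Phi(\xi)=\epsilon^{-1}b_1(\xi_1/\epsilon)\,b_2(\xi_2)$, where $b_1,b_2\in C_c^\infty(\R)$ are even and have integral one. Choose $b_2$ supported so far from the origin that $\mu(0,\cdot)=1$ on the support of $\hat\Phi$ for all $\epsilon\le1$. The left side of \eqref{false} equals $1$, while the right side is $O(\epsilon^{1/2})$. This contradiction proves the theorem.
\end{proof}

\end{document}
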